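\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{booktabs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\aj}{aj}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\IC}{IC}
\def\cC{\mathcal{C}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\fS{\mathfrak{S}}
\def\sO{\mathsf{O}}
\def\sR{\mathsf{R}}
\def\bC{{\mathbb C}}
\def\bG{{\mathbb G}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}

\begin{document}

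\title[Abel--Jacobi maps and $E_6$]{The Abel--Jacobi map of moduli spaces on a cubic threefold and representations of $E_6$ (for primitive classes)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all non-constant summands in the decomposition theorem for the Abel--Jacobi map of the moduli spaces of stable objects of primitive class in the Kuznetsov component of a smooth cubic threefold. They correspond to irreducible representations of $E_6$. Their multiplicities are given by Betti numbers of moduli spaces on a cubic surface, which we compute by a wall crossing recursion starting from the $27$ lines.
\end{abstract}
\maketitle

\section{Introduction}

Let $X\subset\bP^4$ be a smooth complex cubic threefold, $J$ its intermediate Jacobian and $\cK_X$ its Kuznetsov component. Li, Lin, Pertusi and Zhao \cite{LLPZ} showed that the moduli spaces $M(v)$ of stable objects in $\cK_X$ resemble moduli spaces of bundles on a curve. For primitive $v$ they are smooth, projective and irreducible, and if $\dim M(v)>5$ then the Abel--Jacobi map
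$$\pi\colon M(v)\to J$$
is surjective and its general fibre is a Fano manifold.

For a curve the corresponding map is the determinant. It is isotrivial, and by Harder and Narasimhan \cite{HN} its direct image sheaves are constant. For $X$ the fibres degenerate, and the problem is to describe $R\pi_*\bC$. To our knowledge a description is available only for the three smallest moduli spaces. These are the Fano surface $F$ of lines \cite{BMMS,PY}, the blow-up of the theta divisor in its singular point \cite{BBF}, and the blow-up of $J$ along $F$ \cite{Druel}, which belongs to a non-primitive class. Here we find the non-constant part of $R\pi_*\bC$ for every primitive $v$.

The answer has two ingredients. Kr\"amer \cite{Kr1} proved that the convolution powers of $\delta_F:=\bC_F[2]$ on $J$ decompose like the tensor powers of a $27$-dimensional representation $V$ of $E_6$. So each irreducible representation $V_\nu$ of $E_6$ defines a simple perverse sheaf $\delta_\nu$ on $J$. On the other hand, for a smooth hyperplane section $S\subset X$ the group $\Lambda=\Pic(S)/\bZ K_S$ is the weight lattice of $E_6$. In Section \ref{sec:forms} we define smooth projective moduli spaces $M_S(v,\lambda)$ of stable objects on $S$, indexed by $\lambda\in\Lambda$. We write $P(-,t)$ for the Poincar\'e polynomial.

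\begin{theorem*}
For every primitive class $v$ there are integers $m_{\nu,i}\geq0$ with
$$R\pi_*\bC[\dim M(v)]\cong\bigoplus_{\nu,i}\delta_\nu[-i]^{\oplus m_{\nu,i}}\ \oplus\ (\text{a sum of shifts of }\bC_J).$$
They are determined by the identity of characters
$$\sum_{\nu,i}m_{\nu,i}\,t^i\ch V_\nu=\sum_{\lambda\in\Lambda}t^{-\dim M_S(v,\lambda)}P(M_S(v,\lambda),t)\,e^\lambda .$$
The right hand side is computed by the recursion of Theorem \ref{recursion}.
\end{theorem*}

We do not determine the multiplicities of the constant sheaves, that is, the monodromy invariant part of the cohomology of the fibres. They do not contribute to cohomology with twisted coefficients, so we do obtain the Betti numbers of $M(v)$ with coefficients in any non-trivial rank one local system from $J$ (Corollary \ref{twisted}).

In the coordinates of Section \ref{sec:prelim} the first cases are as follows. We put $[n]=t^{n-1}+t^{n-3}+\dots+t^{1-n}$, and $V_{1728}$ is the largest summand of $V^*\otimes\mathfrak e_6$.
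\begin{center}
\begin{tabular}{ccl}
\toprule
$v$ & $\dim M(v)$ & $\sum m_{\nu,i}t^iV_\nu$\\
\midrule
$(1,0)$ & $2$ & $V$\\
$(1,1)$ & $4$ & $\mathfrak e_6+[3]$\\
$(2,1)$ & $8$ & $\wedge^2V^*+[3]\,V$\\
$(3,1)$ & $14$ & $V_{1728}+[3]\wedge^2V+([5]+[3]+1)\,V^*$\\
\bottomrule
\end{tabular}
\end{center}
The first two rows agree with \cite{Kr1} and \cite{BBF}. That invariants of a cubic surface should assemble into characters of $E_6$ is familiar from physics, see for instance \cite{HKP}. In our situation the group is supplied by the threefold.

The proof is arranged as follows. Section \ref{sec:prelim} fixes the notation. In Section \ref{sec:forms} we show that the zero scheme of the one-form on $M(v)$ defined by the equation of $S$ is the disjoint union of the $M_S(v,\lambda)$ (Proposition \ref{zeros}). This extends the classical fact that a general one-form on $F$ vanishes at $27$ lines.

In Section \ref{sec:wall} we compare two stability conditions on maps $P\to E$, where $P$ is the object attached to a line. One bounds the phases of $E$ and the other those of the cone. This way of counting pairs goes back to Reineke and Bridgeland \cite{Reineke,Br1}. Combined with Serre duality, it gives equations that determine the Betti numbers of all $M_S(v,\lambda)$ (Theorem \ref{recursion}).

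In Section \ref{sec:application} the same comparison on $X$ shows that $R\pi_*\bC$ is built from convolution powers of $\delta_F$ (Proposition \ref{generated}). Correspondences of this kind were used birationally in \cite{LLPZ}, whereas we have to keep track of all their strata. In Section \ref{sec:main} we combine these results, using Kr\"amer's description of weights by vanishing cycles \cite{Kr2}.

\section{Preliminaries: Kuznetsov components and classes of stacks}\label{sec:prelim}

\subsection{Kuznetsov components and stability}
Let $i\colon S=\{h=0\}\hookrightarrow X$ be a smooth hyperplane section, and put
$$\cK_X=\langle\cO_X,\cO_X(1)\rangle^\perp\subset D^b(X),\qquad \cK_S=\langle\cO_S\rangle^\perp\subset D^b(S).$$
On either category let $\sO(E)=L_{\cO}(E(1))$, where $L_\cO(A)$ is the cone of $R\Gamma(A)\otimes\cO\to A$, and let $\sR=\sO^{-1}[1]$. By \cite{Ku} the functor $\sO$ is an autoequivalence, $\sR^3\cong[1]$, and the Serre functor is $\sR^5$ on $\cK_X$ and $\sR^4$ on $\cK_S$. The \emph{fibre} of a morphism is its cone shifted by $[-1]$.

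The numerical Grothendieck group of $\cK_X$ has the basis $\alpha=[I_\ell]$, $\beta=\sR\alpha$, where $\ell$ is a line, and $\sR\beta=\beta-\alpha$. We write $(a,b)=a\alpha+b\beta$. The Euler form is
$$\chi(\alpha,\alpha)=\chi(\beta,\beta)=\chi(\beta,\alpha)=-1,\qquad\chi(\alpha,\beta)=0.$$
The stability condition of \cite{BLMS} is invariant under $\sO$ up to the action of $\widetilde{\mathrm{GL}}{}_2^+(\mathbb R)$ \cite{PY}. As in \cite[Section 5]{LLPZ} we normalize it so that $\sR$ is a rotation. The central charge is then $a+be^{\pi i/3}$, and the slicing $\cP$ satisfies
$$\sR\,\cP(\phi)=\cP(\phi+\tfrac13),\qquad I_\ell\in\cP(0).$$
Semistable objects of given class and phase form an open substack of finite type of the stack of complexes, with a proper good moduli space \cite{BLMNPS}. For primitive $v=(a,b)$ this space $M(v)$ is smooth, projective and irreducible of dimension $1+a^2+ab+b^2$ \cite{LLPZ}. The points of $M(\alpha)=F$ are the sheaves $I_\ell$ \cite{BMMS,PY}.

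Serre duality gives
\begin{equation}\label{vanishing}
\Ext^n(E,E')=0\quad\text{for }n\geq2,\ E\in\cP(-\infty,\phi],\ E'\in\cP(\phi-\tfrac13,\infty).
\end{equation}
We will also use that
\begin{equation}\label{lines}
\Hom(I_\ell,\sR I_{\ell'})=\Ext^1(I_\ell(1),I_{\ell'})=\Ext^1(\cO_\ell(1),\cO_{\ell'}),
\end{equation}
which follows from $I_{\ell'}\in\cK_X$ and $\RHom(\cO_\ell(1),\cO_X)=0$. For distinct lines this group is non-zero exactly when the lines meet.

\subsection{The Abel--Jacobi map}
The Deligne cohomology group $H^4_{\mathcal D}(X,\bZ(2))$ is an extension of $\bZ$ by $J$. Fix an element $o$ of degree one such that $3o$ is the square of the hyperplane class, and put
$$\aj(E):=c_2(E)-\deg c_2(E)\cdot o\ \in J.$$
This is additive in exact triangles and is unchanged by twisting with $\cO(1)$. Hence $\aj(\sR E)=-\aj(E)$. It defines the map $\pi$, and in particular the Albanese embedding $F\subset J$.

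\subsection{Generating series}
We count stacks of finite type with affine stabilizers in the Grothendieck ring of stacks \cite{Br2}, and write $q$ for the class of the affine line. A morphism that is an equivalence on $\bC$-points induces an equality of classes. Stacks of objects of $\cK_X$ are regarded as stacks over $J$ by means of $\aj$, and their classes are multiplied using the addition of $J$. Stacks of objects of $\cK_S$ are regarded as stacks over a point.

The \emph{series} of a stack $Z$ of objects, possibly with additional data, is $\sum_w[Z_w]x^w$, where $w$ runs through the numerical classes. For a single object $P$, taken without its automorphisms, we denote the series by $x^P$. We use two products:
$$x^w\cdot x^{w'}=x^{w+w'},\qquad x^w*x^{w'}=q^{-\chi(w',w)}x^{w+w'}.$$
Suppose that $Z',Z''$ parametrize objects $E',E''$ with $\Ext^n(E'',E')=0$ for $n\neq0,1$. Then the stack of extensions $E'\to E\to E''$ is a vector bundle stack of rank $-\chi(E'',E')$ over $Z'\times Z''$, so its series is the $*$-product of the series of $Z'$ and $Z''$. Each time we use this, the vanishing follows from \eqref{vanishing} and from the fact that the phases differ by less than one.

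\section{One-forms and hyperplane sections}\label{sec:forms}

The restriction $i^*$ maps $\cK_X$ to $\cK_S$. It commutes with $\sO$, because $R\Gamma(E(1))=R\Gamma(i^*E(1))$ for $E\in\cK_X$. Its left adjoint is
$$\Phi\colon\cK_S\to\cK_X,\qquad\Phi(G)=L_\cO(i_*G(1))[-1],$$
which therefore commutes with $\sR$. For a line $\ell\subset S$ we have $\Phi(\cO_\ell(-1))=I_\ell$. The standard triangles for a divisor give, after mutation, the following triangles for the counit and the unit (compare \cite{KP}):
\begin{equation}\label{triangles}
\sR^{-1}E\to\Phi i^*E\to E\xrightarrow{h_E}\sO E,\qquad G\to i^*\Phi G\to\sR^{-1}G.
\end{equation}
Here $h_E$ is the composition $E\xrightarrow{h}E(1)\to\sO E$. The second triangle yields an exact sequence
\begin{equation}\label{les}
\Hom(G,\sR^{-4}G')\to\Hom(G,G')\xrightarrow{\Phi}\Hom(\Phi G,\Phi G')\to\Hom(G,\sR^{-1}G').
\end{equation}
We now pull back the stability condition along $\Phi$. This is an instance of the induction of \cite{Po,MMS}, but we also need to know the image of $\Phi$.

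\begin{lemma}\label{induce}
\begin{enumerate}
\item If $\Phi G\in\cP[\phi,\infty)$ and $\Phi G'\in\cP(-\infty,\phi]$, then $\Hom(G,G')=\Hom(\Phi G,\Phi G')$. In particular $\Phi G=0$ implies $G=0$.
\item An object $E\in\cP(\phi)$ is of the form $\Phi G$ if and only if $h_E=0$.
\item The categories $\cP_S(\phi):=\Phi^{-1}\cP(\phi)$ form a slicing of $\cK_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Assume first that all phases of $\Phi G'$ are smaller than $\phi$. Applying \eqref{les} repeatedly, we see that $\Hom(G,G')$ is a quotient of $\Hom(G,\sR^{-4n}G')$ for every $n$. This group vanishes for $n\gg0$, since $\sR^3=[1]$. In general, this case shows that both outer terms of \eqref{les} vanish.

(2) The counit is split on objects of the form $\Phi G$, so $h_{\Phi G}=0$ for every $G$. Conversely let $h_E=0$. We construct $G_n\in\cK_S$ with
$$\Phi G_n\cong E\oplus E_n,\qquad E_n:=\sR^{-1-4n}E,$$
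starting with $G_0=i^*E$. Let $G_{n+1}$ be the fibre of the map $G_n\to i^*E_n$ adjoint to the projection $\Phi G_n\to E_n$. By the octahedral axiom and \eqref{triangles}, $\Phi G_{n+1}$ is the fibre of a map $E\to\sR^{-1}E_n$. This map decreases the phase, so it is zero, and $\Phi G_{n+1}\cong E\oplus E_{n+1}$.

For $n\gg0$ the cohomology sheaves of $E$ and $E_n$ are separated by an arbitrarily long gap. In the interior of the gap, the definition of $\Phi$ shows that the cohomology sheaves of $i_*G_n(1)$ are free $\cO_X$-modules. They are also torsion, so they vanish. As $S$ is smooth, $G_n$ is the direct sum of its truncations $G$ below and $G'$ above the gap. Both lie in $\cK_S$. Since $\Phi$ has bounded amplitude, $\Phi G\cong E$.

(3) By (1) we only need Harder--Narasimhan filtrations. Let $E=\Phi G$, and let $E_1\to E$ be its factor of largest phase. Since $h_E=0$, the map $h_{E_1}$ factors through $\sR^{-1}(E/E_1)$, so it vanishes. By (2) and (1) the map $E_1\to E$ comes from a map $G_1\to G$. We conclude by induction on the length of the filtration of $E$.
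\end{proof}

By Serre duality, \eqref{vanishing} holds on $S$ even with $\frac23$ in place of $\frac13$.

The semistable $G$ of given phase with $[\Phi G]=v$ form an open substack of the stack of complexes on $S$ \cite{Lieblich}. It is of finite type. Indeed, it is a countable union of open substacks of finite type, and $\Phi$ maps its points bijectively to the constructible set $\{h_E=0\}$. Over $\bC$, a countable cover of such a set by constructible subsets has a finite subcover.

Next we describe numerical classes on $S$. We identify $\Lambda$ with the orthogonal projection of $\Pic(S)$ to $K_S^\perp\otimes\bQ$, and write $(\ ,\ )$ for the negative of the intersection form. The lines give $27$ weights $\mu$, and $(\mu,\mu')$ is $\frac43$, $\frac13$ or $-\frac23$ for equal, disjoint or meeting lines. For $G\in\cK_S$ let $\lambda(G)\in\Lambda$ be the image of $c_1(G)$. Then $\lambda(\sR G)=-\lambda(G)$.

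On numerical classes, the kernel of $\Phi$ consists of the classes of rank and degree zero. It is the root lattice, on which $\chi=(\ ,\ )$ and $\sR=-1$. So we can write classes as $(a,b,\lambda)$, where $(a,b)=[\Phi G]$ and $\lambda\equiv(a-b)\mu$ modulo roots. Over $\bQ$ the kernel is orthogonal on both sides to the plane $\lambda=0$, because $\sR$ is an isometry without eigenvalue $-1$ on this plane. Serre duality and $\chi(\cO_\ell,\cO_\ell)=1$ now give
\begin{equation}\label{euler}
\chi\big((a,b,\lambda),(a',b',\lambda')\big)=(\lambda,\lambda')-\tfrac13(aa'+bb'-ab'+2ba').
\end{equation}
The group $K_0(S)$ is generated by $\cO_S$, the lines and a point. Checking on these, we find
\begin{equation}\label{ch}
\aj(\Phi G)=c_h(\lambda(G)),\quad\text{where }c_h\colon\Lambda\to J,\ D\mapsto i_*D-\deg(D)\,o.
\end{equation}

For primitive $v$ let $M_S(v,\lambda)$ be the algebraic space of semistable objects of class $(v,\lambda)$. These objects are simple by Lemma \ref{induce} and have no $\Ext^2$. Thus $M_S(v,\lambda)$ is smooth, and it is empty for almost all $\lambda$.

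\begin{proposition}\label{zeros}
There is an isomorphism $H^0(X,\cO(1))\to H^0(J,\Omega^1)$, $h\mapsto\eta_h$, with the following property. If $v$ is primitive and $S=\{h=0\}$ is smooth, then $\Phi$ identifies $\coprod_\lambda M_S(v,\lambda)$ with the zero scheme of $\pi^*\eta_h$ on $M(v)$.
\end{proposition}

\begin{proof}
The Serre functor of $\cK_X$ is $\sO[1]$, so $h_E\in\Hom(E,\sO E)=\Ext^1(E,E)^\vee$. By relative duality this defines a one-form $\omega_h$ on $M(v)$. A family $\mathcal E$ factors through its zero scheme if and only if $h_{\mathcal E}=0$.

Compose the transformation $E\mapsto h_E$ with the unit of the left projection to $\cK_X$ and the counit of the right projection. We obtain a transformation from the identity of $D^b(X)$ to $(-)\otimes K_X[2]$. All maps involved are induced by maps of kernels, so it is given by an element
$$\eta_h\in\Ext^2_{X\times X}(\cO_\Delta,\Delta_*K_X)=\bigoplus_{r+s=2}H^s(\wedge^rT_X\otimes K_X)=H^1(\Omega_X^2)=H^0(J,\Omega^1).$$
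Such an element acts on $E$ by contraction with the Atiyah class \cite{BF2}. Hence, up to a universal sign, $\omega_h(\xi)=\int_X\eta_h\wedge\mathrm{tr}(\mathrm{At}(E)\circ\xi)$ for $\xi\in\Ext^1(E,E)$. The trace is the derivative of the Abel--Jacobi class of $\ch_2$ in the direction $\xi$ \cite{BF1}. After rescaling $\eta$ by a universal constant we get $\omega_h=\pi^*\eta_h$ for all $v$.

We have $h_{I_\ell}=0$ if and only if $h\colon I_\ell\to I_\ell(1)$ factors through $H^0(I_\ell(1))\otimes\cO_X$. As $\Hom(I_\ell,\cO_X)=\bC$, this means that $h$ vanishes on $\ell$. So $\eta_h\neq0$ for $h\neq0$, and $\eta$ is an isomorphism of five-dimensional spaces.

Let $Z$ be the zero scheme of $\omega_h$. By Lemma \ref{induce}, the smooth space $\coprod M_S(v,\lambda)$ maps bijectively to $Z$. The map is injective on tangent spaces by \eqref{les}, since $\Hom(G,\sR^{-1}G)=0$. Conversely, let $\xi$ be tangent to $Z$ at $E=\Phi G$. Then $h_{\mathcal E}=0$ for the corresponding family over the dual numbers. The self-extension $E_\xi$ of $E$ is the direct image of this family on $X$, so $h_{E_\xi}=0$. By Lemma \ref{induce} the extension $E\to E_\xi\to E$ is the image of a self-extension of $G$. Thus the map is bijective on tangent spaces. It follows that $\dim_EZ\geq\dim T_EZ$, so $Z$ is smooth and the map is an isomorphism.
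\end{proof}

\begin{lemma}\label{diagonal}
The integral cohomology of $M_S(v,\lambda)$ is torsion free and concentrated in even degrees.
\end{lemma}

\begin{proof}
We use the argument of Ellingsrud--Str{\o}mme and Beauville \cite{ES,Beauville}. The space $M=M_S(v,\lambda)$ is projective by Proposition \ref{zeros}. It carries a universal family, because $\chi$ is unimodular on $K_0(\cK_S)$ and the class is primitive. On $M\times M$ the relative $\RHom$ between the two families is a two-term complex of rank $1-\dim M$, whose degeneracy scheme is the diagonal. Hence $[\Delta]=\pm c_{\dim M}(-\RHom)$. Since $D^b(S)$ has a full exceptional collection, this is a sum of exterior products of algebraic classes. Letting $[\Delta]$ act on $H^*(M,\bZ)$ proves the claim.
\end{proof}

\section{Wall crossing for maps from a line}\label{sec:wall}

The first two lemmas of this section hold both in $\cK_X$ and in $\cK_S$, and we write $\cP$ for either slicing. Fix a line $\ell$. Let $P_0$ be $I_\ell$ on $X$ and $\cO_\ell(-1)$ on $S$, and put $P_j=\sR^jP_0$. This is a stable object of phase $j/3$, and $P_{j+3}=P_j[1]$. Put
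$$\cC=\cP(0,\tfrac13),\qquad\cT_0=\cP(0),\qquad\cT_1=\cP(\tfrac13).$$
Let $A,B_0,B_1$ be the series of these three categories, the zero object included. They are power series with respect to the \emph{degree} $a+b$. The Harder--Narasimhan filtration gives
\begin{equation}\label{HNformula}
A=\prod_{\frac13>\phi>0}(\text{series of }\cP(\phi)),
\end{equation}
a $*$-product in decreasing order. So $A$ determines the semistable stacks recursively. For primitive $v$ the class of such a stack is that of the moduli space divided by $q-1$.

Each argument below has a \emph{dual}, obtained by reversing arrows and exchanging $\phi\leftrightarrow\frac13-\phi$, $a\leftrightarrow b$ and $P_j\leftrightarrow P_{1-j}$. The next lemma says that taking a cone moves the phases at most onto the boundary of $\cC$.

\begin{lemma}\label{cone}
Let $E\in\cP[0,\frac13)$ and $j\in\{0,-1\}$. The cone of a non-zero map $P_j\to E$ has phases $\leq\frac13$. Dually, for $E'\in\cP(0,\frac13]$ and $j\in\{1,2\}$, the fibre of a non-zero map $E'\to P_j$ has phases $\geq0$.
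\end{lemma}

\begin{proof}
The object $P_j$ is simple in the heart $\cP[\frac j3,\frac j3+1)$, so the map is injective there. Suppose that the part $U\subset E/P_j$ with phases $>\frac13$ is non-zero. Then its coordinate $a(U)$ is at most $-1$. Since $a(P_j)=1$, the preimage of $U$ in $E$ has $a\leq0$. But a non-zero subobject of $E$ has phases in $[\frac j3,\frac13)$, and hence $a>0$.
\end{proof}

For $j\in\{0,-1\}$ let $\cU_j$ be the stack of triangles
$$P_j\xrightarrow{f}E\to E'\xrightarrow{e}P_{j+3},\qquad E\in\cP[0,\tfrac13),\quad E'\in\cP(0,\tfrac13],$$
graded by the class of $E$. These are short exact sequences in the heart $\cP[-\frac13,\frac23)$. Let $C$ be the series of the part of $\cU_0$ where $E'\in\cT_1$, and let $C'$ be its dual. Let $N_j$ and $N^j$ be the series of objects $E\in\cC$ equipped with a non-zero map $P_j\to E$, respectively $E\to P_j$.

\begin{lemma}\label{pairs}
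\begin{enumerate}
\item We have $N_0+x^{P_0}\cdot A=C*A$ and $N^1+x^{P_1}\cdot A=A*C'$.
\item The series of objects $T\in\cT_1$ equipped with an arbitrary map $e\colon T\to P_3$ is $B_1*\big((x^{P_0})^{-1}\cdot C\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We stratify $\cU_0$ in two ways. By Lemma \ref{cone}, the part where $E\in\cC$ has series $N_0$. If $E\notin\cC$, let $E\to T$ be its Harder--Narasimhan quotient in $\cT_0$. The cokernel of $P_0\to T$ lies in $\cT_0$ and is a quotient of $E'$, so it is zero. Thus $P_0\cong T$, the sequence splits and $E'\in\cC$. Since $\Hom(E',P_0)=0$, this part has series $x^{P_0}\cdot A$.

On the other hand, let $T\subset E'$ be the Harder--Narasimhan factor in $\cT_1$, possibly zero, and let $K\subset E$ be its preimage. Then $P_0\to K\to T$ is counted by $C$, and $E/K\in\cC$. Conversely, every extension of an object of $\cC$ by such a $K$ gives a point of $\cU_0$. So the series of $\cU_0$ is $C*A$. The second identity is dual.

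(2) The fibre of $e$ lies in $\cP[0,\frac13]$. Its Harder--Narasimhan factor $T'\in\cT_1$ maps injectively to $T$, because $\Hom(\cT_1,P_0)=0$. It is the largest subobject of $T$ in $\cT_1$ on which $e$ vanishes. The map $e$ factors uniquely through $T/T'$, and the resulting pair is counted by $C$. Conversely, the extension of $T/T'$ by $T'$ can be chosen freely.
\end{proof}

On the surface these identities close up. For a line of weight $\mu$ the objects $P_0,P_1$ have classes $p_0=(1,0,\mu)$ and $p_1=(0,1,-\mu)$. Let $\tau$ be the automorphism $x^w\mapsto q^{\chi(p_0,w)}x^w$. In the next theorem all products and inverses are taken with respect to $*$.

\begin{theorem}\label{recursion}
On $S$ we have, for each of the $27$ weights $\mu$,
\begin{equation}\label{maineq}
\Big(1+q^{-1}x^{p_1}+\tau(B_1)^{-1}x^{p_0}B_1\Big)\,A=\tau(A)\,\Big(1+x^{p_0}+q^{-1}\tau(B_0)\,x^{p_1}B_0^{-1}\Big).
\end{equation}
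Pass to virtual Poincar\'e polynomials, so that $q=t^2$. Then these equations have a unique solution over $\bQ(t)$ with finitely many terms in each degree such that:
\begin{enumerate}
\item $A-1$ involves only classes with $a,b\geq1$;
\item $B_0$ involves only classes $(k,0,\lambda)$, and begins with $1+\frac1{q-1}\sum_\mu x^{(1,0,\mu)}$;
\item $B_1$ is obtained from $B_0$ by the substitution $x^{(k,0,\lambda)}\mapsto x^{(0,k,-\lambda)}$.
\end{enumerate}
Together with \eqref{HNformula} they determine all $P(M_S(v,\lambda),t)$.
\end{theorem}

\begin{proof}
For $T\in\cT_1$ we have $\Ext^2(T,P_0)=0$ on $S$, so $\dim\Hom(T,P_3)=-\chi(T,P_0)$. By Serre duality $\chi(w,p_1)=-\chi(p_0,w)$. Thus Lemma \ref{pairs}(2) and its dual read
$$x^{p_0}*B_1=\tau(B_1)*C,\qquad B_0*x^{p_1}=C'*\tau^{-1}(B_0).$$
For $E\in\cC$ we have $\Ext^1(P_0,E)=\Hom(E,P_1)^\vee$, and the higher groups vanish. Therefore $A+N_0=\tau(A+N^1)$. We insert Lemma \ref{pairs}(1) and use
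$$x^{p_0}\cdot A=\tau(A)*x^{p_0},\qquad\tau(x^{p_1}\cdot A)=q^{-1}x^{p_1}*A,\qquad\tau(x^{p_1})=q^{-1}x^{p_1}.$$
This gives \eqref{maineq}. Condition (1) is clear, (3) comes from $\sR$, and (2) holds because $h_{I_\ell}=0$ exactly for $\ell\subset S$.

To prove uniqueness, write $\delta A$ and $\delta B$ for the differences of the series $A$ and $B_0$ of two solutions. Call the classes $(a,a,0)$ \emph{special}. We show by induction on $n\geq2$ that $\delta B$ vanishes in degrees $<n$, and that $\delta A$ vanishes in degrees $\leq n$, except possibly at a special class of degree $n$.

\emph{Step 1: $\delta B$ vanishes in degree $k=n-1$.} For $k=1$ this is (2), so let $k\geq2$. Abbreviate $\delta A_\kappa=\delta A_{(k,1,\kappa)}$ and $\delta B_\lambda=\delta B_{(k,0,\lambda)}$. Consider the coefficient of $x^{(k,1,\kappa)}$ in \eqref{maineq}. A special class of degree $n-1$ contributes to it only if $k=2$ and $\kappa=\mu$. In all other cases \eqref{euler} and the induction hypothesis give, up to a non-zero factor,
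\begin{equation}\label{homogeneous}
\big(q^{(\mu,\kappa)-(k-1)/3}-1\big)\,\delta A_\kappa=\big(q^{(\mu,\kappa+\mu)+2k/3}-1\big)\,\delta B_{\kappa+\mu}.
\end{equation}
Suppose that $\delta A_\kappa\neq0$, with $\kappa$ of maximal length. Let $D$ be the set of lines whose weight satisfies $\mu\neq\kappa$ and $(\mu,\kappa)\neq(k-1)/3$. Then $|D|\geq9$. Indeed, if $\kappa$ is the weight of a line, $D$ contains the ten lines meeting it. Otherwise $D$ meets each of the $45$ coplanar triples, since their weights sum to zero, and each line lies in five triples.

Take distinct $\mu,\mu'\in D$ with $(\mu,\kappa)\leq(\mu',\kappa)$. By \eqref{homogeneous} we have $\delta B_{\kappa+\mu'}\neq0$. The weight $\kappa'=\kappa+\mu'-\mu$ is longer than $\kappa$, so $\delta A_{\kappa'}=0$. If $k=2$ then $(\kappa,\kappa)\geq\frac43$, so $\kappa'\neq\mu$. Hence \eqref{homogeneous} applies to $\kappa'$ and $\mu$, and it forces
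$$(\mu,\mu')=-\tfrac{2k}3-(\mu,\kappa).$$
So if we order $D$ by increasing $(\mu,\kappa)$, each line meets either all later lines or none of them. On $S$ at most three lines meet pairwise, and at most six are pairwise disjoint. The last line can be counted in both groups, so $|D|\leq3+6-1=8$. This contradiction shows that all $\delta A_\kappa$ vanish.

Given $\lambda$, the count of triples shows that at least nine weights satisfy $(\mu,\lambda)\geq0$. Choose one with $2\mu\neq\lambda$. Then \eqref{homogeneous} gives $\delta B_\lambda=0$.

\emph{Step 2: non-special classes $w=(a,b,\lambda)$ of degree $n$.} By Step 1 and (3), the coefficient of $x^w$ gives $(q^{\chi(p_0,w)}-1)\delta A_w=0$, unless $w-p_0$ or $w-p_1$ is special. This excludes at most one $\mu$. The remaining weights span $\Lambda\otimes\bQ$ affinely, so $\chi(p_0,w)=\frac{b-a}3+(\mu,\lambda)$ is non-zero for one of them.

\emph{Step 3: the special class $u=(a,a,0)$ of degree $n-1$.} The coefficient of $x^{u+p_0}$ now gives $(q^a-1)\delta A_u=0$.

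This completes the induction. For the last assertion, note that a power of $\sR$ maps any primitive class to $\alpha$ or to a class with $a,b\geq1$.
\end{proof}

\begin{remark}
In each degree the proof solves a linear system for the new coefficients. Only finitely many $\lambda$ have to be considered, because every object is an extension of stable ones, and their classes satisfy $\chi(w,w)\leq1$. The result does not depend on $S$.
\end{remark}

\section{Application to classes of moduli spaces on the threefold}\label{sec:application}

We now work in $\cK_X$. Call a simple perverse sheaf on $J$ \emph{admissible} if, up to shift and translation, it is a direct summand of a convolution product of copies of $\delta_F$ and $\delta_{-F}$. The empty product is allowed.

We send the class of a variety $g\colon Z\to J$ to $[g_!\bQ]$ in the Grothendieck ring of mixed Hodge modules on $J$, completed in the direction of negative weights. This extends to stacks, since $q$ and all $q^n-1$ are invertible there. Let $\fS$ be the closed subgroup spanned by the simple Hodge modules whose complexified perverse sheaf is a sum of admissible ones. By the decomposition theorem $\fS$ is a subring. It contains all $(q^n-1)^{-1}$ and is stable under translations, under $-1\colon J\to J$ and under duality.

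No cancellation occurs in the class of a pure complex, because the weight determines the sign. So for $Z$ smooth and projective, $[Z]\in\fS$ holds if and only if all simple summands of $Rg_*\bC$ are admissible. If in addition $Z$ surjects onto a proper space $Z'$ over $J$, then the direct image of $\IC_{Z'}$ is a summand of $Rg_*\bC$ up to shift, so its class lies in $\fS$ too.

Let $b_k$ be the coefficient of $x^{k\beta}$ in $B_1$.

\begin{lemma}\label{rays}
The classes $b_k$ and $[M(1,k)]$ and the coefficients of $C$ and $C'$ lie in $\fS$.
\end{lemma}

\begin{proof}
An object of $\cP[0,\frac13)$ with $a=1$ is stable, since each of its stable factors has $a>0$. For $k\geq1$ and $j\in\{0,-1\}$ consider the projective scheme
$$Y_k^j=\{(\ell,E,[f])\mid\ell\in F,\ E\in M(1,k),\ 0\neq f\in\Hom(P_j,E)\}.$$
By Lemma \ref{cone} the cone $T$ of $f$ lies in $\cT_1$, and it has class $(k-j)\beta$. So $Y_k^j$ is also an open substack of the stack of triples $(\ell,T,e\colon T\to P_{j+3})$. The stack of the $T$ is smooth. The map $\Ext^1(T,T)\to\Ext^1(T,P_{j+3})$ is surjective, because $\Ext^2(T,E)=0$. Hence $Y_k^j$ is smooth of dimension $2-\chi(T,E)$.

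We have $b_1,[M(1,0)]\in\fS$. Assume that $b_1,\dots,b_k$ and $[M(1,k-1)]$ lie in $\fS$.

\emph{Step 1: $[M(1,k)]\in\fS$.} Let $y_r$ be the class of $Y^0_r$, mapped to $J$ by $\aj(E)$, and let $y_0$ be the class of $F\subset J$. For $T\in\cT_1$ of class $k\beta$, Serre duality gives $\dim\Hom(T,P_3)=k+\dim\Hom(P_1,T)$. A non-zero map $P_1\to T$ is injective, and $\aj(P_0)+\aj(P_1)=0$. Thus Lemma \ref{pairs}(2), with $\ell$ varying in $F$, gives
\begin{equation}\label{rayformula}
\sum_{r=0}^kq^{r(k-r)}\,b_{k-r}\,y_r=q^k\,y_0\,b_k+q^{2k-1}\,[F\to\{0\}]\,b_{k-1}.
\end{equation}
By induction $y_k\in\fS$.

It remains to show that $Y^0_k\to M(1,k)$ is surjective. Both spaces have dimension $k^2+k+2$ and the target is irreducible. So it suffices to find a point at which the tangent space $\Hom(P_0,T)$ of the fibre vanishes. Take distinct lines $\ell_1,\dots,\ell_k$ disjoint from $\ell$, and put $T=\bigoplus\sR I_{\ell_r}$. Then $\Hom(P_0,T)=0$ by \eqref{lines}. There is a map $e\colon T\to P_3$ that is non-zero on every summand. It vanishes on no non-zero subobject in $\cT_1$, so its fibre lies in $\cP[0,\frac13)$ and gives the required point.

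\emph{Step 2: $[Y_k^{-1}]\in\fS$, where the map to $J$ is $\aj(T)=\aj(E)+\aj(P_0)$.} By Serre duality $\dim\Hom(P_{-1},E)=k+\dim\Hom(E,P_1)$. So
$$[Y_k^{-1}]=[\bP^{k-1}]\,y_0\,[M(1,k)]+q^k[Y'],$$
where $Y'$ parametrizes $\ell$, $E$ and a non-zero map $E\to P_1$ up to scalars. By Lemma \ref{cone} the fibre $E^\circ$ of such a map lies in $M(1,k-1)$. Conversely, a non-split extension of $P_1$ by $E^\circ$ has no subobject in $\cT_1$, so it is stable. The group $\Ext^1(P_1,E^\circ)$ has dimension $k$, except that it has dimension two if $k=1$ and $E^\circ=P_0$. The map $Y'\to J$ is $\aj(E^\circ)$. Hence $[Y']\in\fS$.

\emph{Step 3: $b_{k+1}\in\fS$.} Let $M_n$ be the closure of the stable locus in the good moduli space of class $n\beta$. We claim that the image of $Y_k^{-1}$ contains $M_{k+1}$ (compare the stratification theorem of \cite{LLPZ}). For $T\in\cT_1$ and varying $\ell$, the complex $\RHom(T,P_2)$ on $F$ has two terms and rank zero. By Riemann--Roch, the rational Chern class of its determinant depends linearly on $[T]$. For $[T]=\beta$ this class is non-zero, since by \eqref{lines} the complex is acyclic generically but not everywhere. So for every $T\neq0$ there are a line and a non-zero map $e\colon T\to P_2$. If $T$ is stable of class $(k+1)\beta$, the fibre of $e$ has no subobject in $\cT_1$, and by Lemma \ref{cone} it lies in $M(1,k)$. This proves the claim. By Step 2, the class of the direct image of $\IC_{M_{k+1}}$ on $J$ lies in $\fS$.

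Now we use the cohomological integrality theorem \cite{BDIKP}, \cite[Theorem 1.3]{HK}, which for quivers goes back to \cite{MR}. The stack of objects of $\cT_1$ of class $n\beta$ is smooth, with affine diagonal and a good moduli space. It is symmetric because $\chi$ is symmetric on $\bZ\beta$, and determinants of cohomology provide the equivariant parameters required there. The theorem says that the direct image of $\bQ$ on the good moduli space is a sum of shifts and twists of direct summands of the complexes
$$\oplus_*\big(\IC_{M_{n_1}}\boxtimes\dots\boxtimes\IC_{M_{n_r}}\big),\qquad n=n_1+\dots+n_r.$$
On $J$ these become convolution products. Taking $n=k+1$ and dualizing, we get $b_{k+1}\in\fS$.

This completes the induction. Formula \eqref{rayformula} with $F$ replaced by the single point $\ell$ proves the claim for $C$. The claim for $C'$ is dual, since $\sR$ identifies $\cT_0$ with $\cT_1$.
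\end{proof}

\begin{proposition}\label{generated}
For primitive $v$, all simple summands of $R\pi_*\bC$ are admissible.
\end{proposition}

\begin{proof}
By \eqref{HNformula} and rotation it suffices to show that all coefficients $A(a,b)$ lie in $\fS$. Fix $\ell$. We prove this, together with the same statement for $N_{-1}$ and $N^2$, by induction on $n=a+b$.

By Lemmas \ref{pairs}(1) and \ref{rays} and the induction hypothesis, the coefficients of $N_0$ and $N^1$ of degree $n$ lie in $\fS$. For $E\in\cC$ of class $(a,b)$, Serre duality gives
\begin{align*}
\dim\Hom(P_{-1},E)&=b+\dim\Hom(E,P_1),\\
\dim\Hom(E,P_2)&=a+\dim\Hom(P_0,E).
\end{align*}
Hence in degree $n$ we have
\begin{equation}\label{congruence}
N_{-1}(a,b)\equiv(q^b-1)A(a,b),\qquad N^2(a,b)\equiv(q^a-1)A(a,b)\mod\fS.
\end{equation}

Let $a\geq1$, $b\geq2$ and $a+b=n$. Consider the part $\cU$ of $\cU_{-1}$ where $[E]=(a+1,b-1)$, so that $[E']=(a,b)$. We stratify it by the class $k\alpha$ of the Harder--Narasimhan quotient $T\in\cT_0$ of $E$. By Lemma \ref{cone}, the stratum $k=0$ has class $N_{-1}(a+1,b-1)$.

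For $k\geq1$ let $E^\circ\in\cC$ be the kernel of $E\to T$. It is non-zero, so $k\leq a$. The cone $T'$ of $P_{-1}\to T$ is also the cone of $E^\circ\to E'$, so its phases are positive. In particular the map $P_{-1}\to T$ is non-zero, and $T'\in\cP(0,\frac13]$ by Lemma \ref{cone}. Conversely, take a triangle $P_{-1}\to T\to T'$ of this kind and any extension $E'$ of $T'$ by $E^\circ$. Then $E=E'\times_{T'}T$ gives a point of the stratum. So the class of the stratum is
$$q^{-\chi(T',E^\circ)}\,A(a+1-k,b-1)\,\Gamma_k,$$
where $\Gamma_k$ is the class of the stack of these triangles, mapped to $J$ by $\aj(T)$. For $k\geq2$ the object $T'$ is stable of class $(k-1,1)$, and by Lemma \ref{cone} $\Gamma_k$ is a translate of $N^2(k-1,1)\in\fS$. Therefore
$$[\cU]\equiv N_{-1}(a+1,b-1)+q^{a+b-1}A(a,b-1)\,\Gamma_1\mod\fS.$$

Dually, we stratify $\cU$ by the Harder--Narasimhan factor of $E'$ in $\cT_1$. The stratum $k=1$ consists of extensions of an object of $\cC$ of class $(a,b-1)$ by $T$, where $P_{-1}\to T\to T'$ is again counted by $\Gamma_1$. Since $-\chi((a,b-1),\alpha)=a+b-1$, we get
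$$[\cU]\equiv(\text{a translate of }N^2(a,b))+q^{a+b-1}A(a,b-1)\,\Gamma_1\mod\fS.$$
The terms with $\Gamma_1$ cancel. By \eqref{congruence}, $A(a,b)\in\fS$ thus implies $A(a+1,b-1)\in\fS$. Finally, $A(1,n-1)=[M(1,n-1)]/(q-1)$ lies in $\fS$ by Lemma \ref{rays}. So all coefficients of $A$ of degree $n$ lie in $\fS$, and by \eqref{congruence} so do those of $N_{-1}$ and $N^2$.
\end{proof}

\section{Computation of the direct image}\label{sec:main}

A perverse sheaf on $J$ is called \emph{negligible} if its Euler characteristic is zero. We need the following results.
\begin{enumerate}
\item[(a)] Modulo negligible objects, $\delta_F$ generates under convolution a Tannakian category with a reductive group $G_F$. Its objects of dimension one are skyscraper sheaves \cite{KW}. The derived group of $G_F^\circ$ is the simply connected group $E_6$, and $\delta_F$ is an irreducible representation of it of dimension $27$ \cite{Kr1}.
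\item[(b)] Let $K$ be a perverse sheaf and $\eta\in H^0(J,\Omega^1)$ a very general form. The vanishing cycles of $K$ for local primitives of $\eta$ are concentrated in degree zero and at finitely many points $z$. Their dimensions $n_z$ are the multiplicities of the characteristic cycle at $(z,\eta)$. Put $w_\eta(K)=\sum n_z[z]$. If $\Gamma\subset J$ is generated by the points occurring in $w_\eta(\delta_F)$, then $\Hom(\Gamma,\bG_m)$ embeds in $G_F$, and its character on an object $K$ of the Tannakian category is $w_\eta(K)$ \cite[Section 1]{Kr2}.
\item[(c)] A simple negligible perverse sheaf is, up to a shift and a twist by a rank one local system, the pull-back of a non-negligible one from the quotient of $J$ by a non-zero abelian subvariety \cite{Schnell,We}.
\item[(d)] The map $\pi_1(F)\to\pi_1(J)$ is surjective with finite kernel \cite{Collino}.
\end{enumerate}

\begin{lemma}\label{group}
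\begin{enumerate}
\item Given $z\in J$, for very general $h$ we have $c_h(\lambda)\neq z$ for all $\lambda\neq0$.
\item We have $G_F=E_6$. For very general $h$, the simple perverse sheaf $\delta_\nu$ corresponding to $V_\nu$ satisfies $w_{\eta_h}(\delta_\nu)=c_h(\ch V_\nu)$.
\item Every admissible sheaf is a translate of some $\delta_\nu$ or is $\bC_J[5]$. For a non-trivial rank one local system $L$, the cohomology $H^*(J,\delta_\nu\otimes L)$ is concentrated in degree zero and has dimension $\dim V_\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The $\lambda$ for which $c_h(\lambda)$ is locally constant in $h$ form a subgroup of $\Lambda$. It is invariant under the monodromy of the hyperplane sections, which acts irreducibly on $\Lambda\otimes\bQ$ by Lefschetz theory. It cannot have finite index, because the points $c_h(\mu)$ sweep out a dense subset of $F$. So it is zero, and the claim follows because $\Lambda$ is countable.

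(2) By (1) the map $c_h$ is injective. By Proposition \ref{zeros} we have $w_{\eta_h}(\delta_F)=\sum_\mu[c_h(\mu)]$, so $\Gamma=c_h(\Lambda)$. A character of $G_F$ is a skyscraper sheaf at a point that lies in $c_h(\Lambda)$ for very general $h$. By (1) this point is $0$, so $G_F$ has no non-trivial characters. The normalizer of $E_6$ in $\mathrm{GL}_{27}$ is $E_6\cdot\bG_m$, and hence $G_F=E_6$. The torus $\Hom(\Lambda,\bG_m)\subset G_F$ has rank six, so it is maximal, and the weights of $\delta_F$ are the $27$ elements $\mu$. Now apply (b).

(3) By (d) we have $H^0(F,L)=H^1(F,L)=0$, so by duality $H^*(J,\delta_F\otimes L)$ is concentrated in degree zero. By the K\"unneth formula the same holds for all convolution products of $\delta_F$ and $\delta_{-F}$. These products are sums of sheaves $\delta_\nu$ and shifts of negligible sheaves. This proves the second claim, since twisting by $L$ preserves the Euler characteristic. It also shows that a negligible summand $K$ has $H^*(J,K\otimes L)=0$ for every non-trivial $L$. By (c) this forces $K$ to be constant.
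\end{proof}

We can now prove the result stated in the introduction.

\begin{theorem}\label{main}
For every primitive class $v$ we have
$$R\pi_*\bC[\dim M(v)]\cong\bigoplus_{\nu,i}\delta_\nu[-i]^{\oplus m_{\nu,i}}\ \oplus\ (\text{a sum of shifts of }\bC_J),$$
where, for any smooth hyperplane section $S$,
$$\sum_{\nu,i}m_{\nu,i}\,t^i\ch V_\nu=\sum_{\lambda\in\Lambda}t^{-\dim M_S(v,\lambda)}P(M_S(v,\lambda),t)\,e^\lambda .$$
\end{theorem}

\begin{proof}
By the decomposition theorem $R\pi_*\bC[\dim M(v)]\cong\bigoplus_iK_i[-i]$ with semisimple perverse sheaves $K_i$. By Proposition \ref{generated} and Lemma \ref{group}, each simple summand of $K_i$ is constant or is the translate of some $\delta_\nu$ by a point $z$.

Let $h$ be very general. By Proposition \ref{zeros} the zero scheme of $\pi^*\eta_h$ is smooth, so the local primitives of this form are Morse--Bott functions. Along $M_S(v,\lambda)$ the vanishing cycles of $\bC[\dim M(v)]$ therefore form a rank one local system with monodromy $\pm1$, shifted by $\dim M_S(v,\lambda)$. This local system is trivial, because $H^1(M_S(v,\lambda),\bZ/2)=0$ by Lemma \ref{diagonal}.

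By \eqref{ch}, the map $\pi$ sends $M_S(v,\lambda)$ to the point $c_h(\lambda)$. Vanishing cycles commute with proper direct images, so
$$\sum_it^i\,w_{\eta_h}(K_i)=\sum_\lambda t^{-\dim M_S(v,\lambda)}P(M_S(v,\lambda),t)\,[c_h(\lambda)].$$
Constant summands contribute nothing to the left hand side, and the translate of $\delta_\nu$ by $z$ contributes $[z]\cdot c_h(\ch V_\nu)$. All contributions are non-negative. Hence $z\in c_h(\Lambda)$, and Lemma \ref{group}(1) gives $z=0$. Since $c_h$ is injective, we obtain the identity of characters. By Theorem \ref{recursion} its right hand side is the same for all smooth $S$.
\end{proof}

\begin{corollary}\label{twisted}
For every primitive $v$ and every non-trivial rank one local system $L$ on $J$,
$$\sum_i\dim H^i(M(v),\pi^*L)\,t^i=\sum_\lambda t^{\dim M(v)-\dim M_S(v,\lambda)}P(M_S(v,\lambda),t).$$
\end{corollary}

\begin{proof}
Tensor the decomposition with $L$. Then use $H^*(J,L)=0$ and Lemma \ref{group}(3).
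\end{proof}

\begin{remark}
Setting $t=-1$ gives the Euler characteristic of $M(v)$. For the four classes listed in the introduction it is $27$, $81$, $432$ and $3024$.

Theorem \ref{main} also describes the monodromy of the Fano fibres. Over a dense open subset of $J$, the non-trivial irreducible constituents of the local systems $R^i\pi_*\bC$ come from those $\delta_\nu$ that have full support, and they occur with the multiplicities found above. For $v=(2,1)$ the non-constant summands are supported on $F$ and $-(F+F)$, so the cohomology of the three-dimensional fibres has trivial monodromy.
\end{remark}

\end{document}
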